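# Hartogs extension into non-Kähler manifolds: a proof of Ivashkovich's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ivashkovich's conjecture on the extension of meromorphic maps from $k$-concave Hartogs figures into manifolds carrying a strictly positive $(k,k)$-form $\Omega$ with $dd^c\Omega\le0$. We deduce that Hartogs' theorem holds, up to finitely many points, for meromorphic maps from a Stein $n$-fold to an arbitrary compact complex $n$-fold. This was known for $n\le3$. Exceptional points can occur only if the target has virtually infinite cyclic fundamental group and no nonzero holomorphic covariant tensors of positive degree.

## 1. Introduction

For $k,d\ge1$, $0<r<1$ and a nonempty open set $U\subset\Delta^d$, the *$k$-concave Hartogs figure* is
$$H^k_d=\big(\Delta^d\times(\Delta^k\setminus\overline{\Delta^k_r})\big)\cup(U\times\Delta^k).$$
We call a real $(j,j)$-form (strictly) positive if it is so on every complex $j$-plane. A manifold $X$ is *disk-convex in dimension $k$* if for each compact $K\subset X$ there is a compact $\hat K$ containing the image of every meromorphic map $\overline{\Delta^k}\dashrightarrow X$ that sends the boundary into $K$. Compact manifolds have this property.

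### Previous results

Building on Siu [Si], Ivashkovich [Iv1] proved that Hartogs extension holds for meromorphic maps into compact Kähler manifolds. It fails for the projection of $\mathbb C^n\setminus0$ onto a Hopf manifold. In [Iv2, §3.1] and [Iv3, §3.1] he proposed the following general description.

**Conjecture.** Let $X$ be disk-convex in dimension $k$ and carry a strictly positive $(k,k)$-form $\Omega$ with $dd^c\Omega\le0$. Then meromorphic maps $H^k_d\dashrightarrow X$ extend to $\Delta^{d+k}\setminus A$, where $A$ is closed and has zero $(2d-1)$-dimensional Hausdorff measure. If $dd^c\Omega=0$, the transversal slices of $A$ are pluripolar, and the images of transversal spheres $S^{2k+1}$ around the minimal $A$ are not homologous to zero.

By Gauduchon's theorem [Ga], every compact manifold of dimension $k+1$ carries such a form with $dd^c\Omega=0$. The conjecture was proved for $k=1$ in [Iv2], and for $(k,d)=(2,1)$ by Ivashkovich and Shiffman [IS]. The case $(2,2)$ is already listed as open in [Iv3, Question 3.2].

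Extension across a compact hole in a Stein $n$-fold, for an arbitrary compact target $X$, was proved by Chazal [Ch] when $\dim X<n$. When $\dim X=n$, extension outside a finite set was proved for $n=2$ in [Iv2] and for $n=3$ in [IS]. The paper [IS] also treats holomorphic maps with discrete fibres, and poses the general case $n\ge4$ as an open problem.

### Results

**Theorem A.** Let $X$ be a complex manifold, disk-convex in dimension $k$, with a strictly positive $(k,k)$-form $\Omega$ such that $dd^c\Omega\le0$. Every meromorphic map $f:H^k_d\dashrightarrow X$ extends meromorphically to $\Delta^{d+k}\setminus A$, where $A$ is closed, locally pluripolar and of Hausdorff dimension at most $2d-2$. The smallest such $A$ has the following properties.

(a) Every point of $A$ has a neighbourhood $P'\times B\subset\mathbb C^{d-1}\times\mathbb C^{k+1}$, a product of balls in affine coordinates, such that $A\cap(\overline{P'}\times\partial B)=\emptyset$ and each slice $A\cap(\{z'\}\times B)$ lies in a product of $k+1$ compact polar sets.

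(b) Suppose $dd^c\Omega=0$. Let $B\Subset\Delta^{d+k}$ be a smoothly bounded open subset of a complex $(k+1)$-plane, with $B\cap A\neq\emptyset$ and $\partial B\cap A=\emptyset$. Then $\langle[d^c\Omega],f_*[\partial B]\rangle<0$.

(c) If $dd^c\Omega=0$ and the periods of $d^c\Omega$ form a discrete group, then $A$ is empty or analytic of pure codimension $k+1$.

**Theorem B.** Let $X$ be any compact connected complex manifold of dimension $n\ge2$.

(a) Every meromorphic map $H^{n-1}_d\dashrightarrow X$ extends outside an analytic set that is empty or of pure codimension $n$.

(b) Let $M$ be a Stein $n$-fold and $K\subset M$ a compact set with connected complement. Every meromorphic map $M\setminus K\dashrightarrow X$ extends to the complement of a finite set.

(c) If some map in (a) or (b) does not extend everywhere, then $\pi_1(X)$ has a finite normal subgroup with quotient $\mathbb Z$, and $H^0(X,(T^*X)^{\otimes m})=0$ for all $m\ge1$. In particular $b_1(X)=1$ and $\kappa(X)=-\infty$.

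Part (c) extends to all dimensions the fact [Iv2] that a surface violating Hartogs' theorem is of class VII.

In §7 we apply these theorems to the question of Ivashkovich and Neji [IN] on pseudoconvexity of sets of weak normality. We do not decide whether $A$ is analytic in Theorem A(c) without the hypothesis on periods. That is not part of the conjecture above, and it is open even for $k=1$.

### Method

The form $\Omega$ controls the volume of the *image* of a $k$-dimensional slice, whereas compactness requires the volume of its *graph*. In [IS] this gap is bridged by geometric reductions that are unavailable in higher dimensions. Lemma 1 bridges it by an integration by parts.

A second difficulty is that for $k\ge3$ the indeterminacy set cannot in general be moved off the boundaries of the slices. We therefore prove a continuity principle with meromorphic boundary data (§§3–4). The use of slice volumes and cycle spaces follows Ivashkovich [Iv2], and §3 adapts Barlet's construction [Ba].

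## 2. Conventions and the volume inequality

We normalize $dd^c\log|z|=\delta_0$ on $\mathbb C$. We write $\omega$ for a Hermitian form on $X$ and $\beta=dd^c|\cdot|^2$ on Euclidean space. Obvious pullbacks are omitted.

For a meromorphic map $f:M\dashrightarrow X$, let $\hat M$ be the canonical desingularization of its graph, with projections $p:\hat M\to M$ and $q:\hat M\to X$. It commutes with restriction to open sets [Wł]. If a submanifold $N\subset M$ is transverse to $p$, then $p^{-1}(N)\to N$ is a proper surjection with connected fibres between manifolds of equal dimension. It is therefore a modification, and it resolves $f|_N$. On integral homology, $f_*=q_*p^!$, where $p^!$ is the transverse preimage.

All cycles are effective and carry the weak topology of currents. We use the following theorems.

* **Bishop, Lelong.** A sequence of $k$-cycles with locally bounded volumes has a convergent subsequence, and the supports converge too. Nonzero compact $k$-cycles in a fixed compact set have volume bounded below.
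* **Kuhlmann** ([Ku]; see [BM, §I.2]). Let $g:S\to T$ be a holomorphic map of reduced complex spaces. Suppose it is *semi-proper*: each point of $T$ has a neighbourhood $N$ with $g(S)\cap N=g(L)\cap N$ for some compact $L\subset S$. Then $g(S)$ is analytic.
* **El Mir** [EM]. A closed positive current defined outside a closed complete pluripolar set, with locally finite mass near that set, extends by zero to a closed current.

**Lemma 1.** Let $D\subset\mathbb C^k$ be bounded and open, $K\subset X$ compact, $0\le\chi\in C_c^\infty(D)$, and $\Omega$ any strictly positive $(k,k)$-form on $X$. For every $k$-cycle $Z$ in $D\times X$ supported in $D\times K$,
$$\int_Z\chi\,(\beta+\omega)^k\le C\int_Z\chi\,\Omega+C\int_{Z\cap(\operatorname{supp}d\chi\times X)}(\beta+\omega)^k .$$
The constant depends only on $D,K,\omega,\Omega$ and a bound for $\|\chi\|_{C^2}$.

*Proof.* Let $b$ be the last integral, and put $m_j=\int_Z\chi\,\omega^j\wedge\beta^{k-j}$. Let $w$ be the coordinate on $D$. For $j<k$, Stokes' theorem gives
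$$m_j=\int_Z|w|^2\,dd^c(\chi\omega^j)\wedge\beta^{k-j-1}.$$
The terms in which $\chi$ is differentiated are $O(b)$. On $K$ the forms $C\omega^{j+1}\pm dd^c(\omega^j)$ are positive for large $C$, and $\beta^{k-j-1}$ is strongly positive. Hence $m_j\le C(m_{j+1}+b)$. Since $m_k\le C\int_Z\chi\Omega$, descending induction finishes the proof. ∎

## 3. Cycles with prescribed boundary

### Traces

Let $Z_0$ be a $k$-cycle in a manifold $Y$ of dimension $k+n$. A *scale* is an open set $V\Subset Y$, with coordinates $(z,\zeta)$ near $\overline V$, such that $V=U\times B\subset\mathbb C^k\times\mathbb C^n$ is a product of polydiscs and $|Z_0|\cap(\overline U\times\partial B)=\emptyset$.

For $Z$ near $Z_0$, the map $z:Z\cap V\to U$ is a branched covering of fixed degree $m$, with sheets $\zeta^{(1)},\dots,\zeta^{(m)}$. The *trace* $z_*\alpha=z_*(\alpha\wedge[Z])$ of a holomorphic $k$-form is a $\bar\partial$-closed $(k,0)$-current. We identify it with a holomorphic function on $U$.

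Let $\tau_V(Z)$ be the tuple of traces of the forms
$$\zeta^a\,dz^I\wedge d\zeta^J,\qquad 0\le a_l\le m,\quad |I|+|J|=k.$$
It depends continuously on $Z$ as an element of the Hilbert space $\mathcal H_V$ of tuples of square-integrable holomorphic functions on $U$. The components with $J=\emptyset$ are the *power sums* of the sheets. They embed $\operatorname{Sym}^m\mathbb C^n$ as a closed algebraic set, and so determine $Z\cap V$.

The next lemma is a form of Barlet's change of projection theorem.

**Lemma 2.** Let $y\in|Z_0|\cap V$. Let $u:(Y,y)\to(\mathbb C^k,0)$ be a holomorphic germ with $y$ isolated in $|Z_0|\cap u^{-1}(0)$, and let $\alpha$ be a germ of holomorphic $k$-form at $y$. There is a holomorphic germ $F$ on $\mathcal H_V\times\mathbb C^k$ such that
$$u_*\alpha(c)=F(\tau_V(Z),c)$$
for $(Z,c)$ near $(Z_0,0)$, the trace being taken over the part of $Z$ near $y$.

*Proof.* Take $y=0$ and put $x_0=\tau_V(Z_0)$. The coefficients in $\xi$ of $\prod_i\langle\xi,\zeta-\zeta^{(i)}(z)\rangle$ are polynomials in $\zeta$ and the power sums. They give functions $g_\nu(x;z,\zeta)$, holomorphic on $\mathcal H_V\times V$, which define $|Z|\cap V$ when $x=\tau_V(Z)$. By the Nullstellensatz,
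$$z_i^N=\sum_j a_{ij}u_j+\sum_\nu b_{i\nu}\,g_\nu(x_0;\cdot)$$
near $0$. Put
$$h_i=\sum_j a_{ij}(u_j-c_j)+\sum_\nu b_{i\nu}\,g_\nu(x;\cdot)=z_i^N+\varepsilon_i .$$
We work in a small scale $U_1\times B_1$ centred at $0$. There $\varepsilon_i\to0$ uniformly as $(x,c)\to(x_0,0)$. For $x=\tau_V(Z)$ we have $h=a(u-c)$ on $|Z|$.

First we claim that
$$u_*\alpha(c)=h_*(\det a\cdot\alpha)(0).\tag{1}$$
Both sides vary continuously when $c$ is perturbed and a small constant matrix is added to $a$. By Sard's theorem we may therefore assume that all zeros of $u-c$ and of $h$ on $|Z|$ are nondegenerate and lie at smooth points. At a zero of $h$ with $u\ne c$ we have $\det a=0$. At a zero with $u=c$ we have $dh=a\,du$. Summing over the zeros gives (1).

Next, fix a small $\delta>0$. For every holomorphic $k$-form $\gamma$ and all small $e\in\mathbb C^k$,
$$h_*\gamma(e)=\frac1{(2\pi i)^k}\int_{|z_1|=\dots=|z_k|=\delta}z_*\Big(\frac{\gamma}{\prod_i(h_i-e_i)}\Big).\tag{2}$$
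To see this, replace $h_i$ by $z_i^N+\lambda\varepsilon_i$ with $|\lambda|<2$. Each side becomes a holomorphic function $J_\gamma(\lambda,e)$ satisfying
$$\partial_\lambda J_\gamma=-\sum_i\partial_{e_i}J_{\varepsilon_i\gamma}.$$
On the right this is immediate. On the left it follows by differentiating $\int_Z\psi(h)\,\gamma\wedge d\bar h_1\wedge\dots\wedge d\bar h_k$ in $\lambda$, for test functions $\psi$. At $\lambda=0$ the two sides agree for all $\gamma$, by the residue theorem. Hence their Taylor series in $\lambda$ agree, which proves (2).

It remains to express the integrand of (2), for $e=0$ and $\gamma=\det a\cdot\alpha$, through $x$. Let $G$ be a coefficient of $\gamma/\prod h_i$. Write $P_l(\zeta_l)=\prod_i(\zeta_l-\zeta_l^{(i)})$ in terms of the power sums. Choosing first $B_1$ and then $U_1$ small, we may assume that $P_l$ has no zero on the $l$-th boundary circle of $B_1$. The integral over the distinguished boundary
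$$\frac1{(2\pi i)^n}\int_{\partial_0B_1}G(z,\eta)\prod_l\frac{P_l(\eta_l)-P_l(\zeta_l)}{P_l(\eta_l)(\eta_l-\zeta_l)}\,d\eta$$
is a polynomial of degree less than $m$ in each $\zeta_l$, with coefficients holomorphic in $(x,c,z)$. On $|Z|$ it equals $G$ for $\zeta\in B_1$ and $0$ otherwise. So the integrand of (2) is a linear combination of the components of $x(z)$ with such coefficients. ∎

### The regular setting

Let $P\subset\mathbb C^d$ be a domain, and let $D_0\Subset D_1\Subset D$ be concentric balls or polydiscs in $\mathbb C^k$. Put
$$R=D\setminus\overline{D_0},\qquad R_1=D\setminus\overline{D_1},\qquad Y=D\times X.$$
Call $f:P\times R\dashrightarrow X$ *regular* if every slice $\{t\}\times R$ is transverse to $p$. The graphs $C_t\subset R\times X$ of the maps $f(t,\cdot)$ then vary continuously.

Fix a regular $f$ and a compact $K\subset X$. Let $\mathcal Z$ be the space of pairs $(t,Z)$, where $Z$ is a $k$-cycle in $Y$, supported in $D\times K$ and equal to $C_t$ over $R$.

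A continuous family of cycles $(Z_s)$ over a reduced space $S$ is called *analytic* if its incidence set $\{(s,y):y\in|Z_s|\}$ is analytic. Its power sums in any scale are then continuous and generically holomorphic, so they are holomorphic over the normalization of $S$. Consequently, equality of two such families in a scale is an analytic condition on $s$.

**Lemma 3.** Let $(t_0,Z_0)\in\mathcal Z$. There are a finite-dimensional germ $(S,s_0)$, a holomorphic map $t:S\to P$ and an analytic family $(Z_s)$ in $Y$, with incidence set proper over $S\times D$, such that $\varphi(s)=(t(s),Z_s)$ satisfies:

1. $\varphi(s_0)=(t_0,Z_0)$, and $Z_s=C_{t(s)}$ over $R_1$;
2. the image under $\varphi$ of every neighbourhood of $s_0$ contains a neighbourhood of $(t_0,Z_0)$ in $\mathcal Z$.

*Proof.* Choose $D_0\Subset D'\Subset D_1$. Take finitely many scales $V_i=U_i\times B_i\Subset D_1\times X$ and polydiscs $U_i''\Subset U_i'\Subset U_i$, so that the sets $V_i''=U_i''\times B_i$ cover $|Z_0|\cap(\overline{D'}\times X)$. Put $V_i'=U_i'\times B_i$. Let
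$$\tau(Z)\in\mathcal H=\bigoplus\mathcal H_{V_i},\qquad\tau'(Z)\in\mathcal H'=\bigoplus\mathcal H_{V_i'}$$
be the collections of traces. The restriction $\rho:\mathcal H\to\mathcal H'$ is a compact operator.

Each $y\in|Z_0|\cap\overline{V_i}$ lies in some $V_j'$ or in $R\times X$. In the first case, Lemma 2 shows that the contribution to $\tau_{V_i}(Z)$ of the sheets near $y$ is holomorphic in $(\tau'(Z),z)$. In the second case it is a trace on the graph of $f$, and is holomorphic in $(t,z)$.

Thus $\overline{U_i}$ is covered by finitely many open sets $O$ such that $\tau_{V_i}(Z)|_O$ is a Hilbert-valued holomorphic function of $(t,\tau'(Z))$. The space $\mathcal H_{V_i}$ embeds as a closed subspace of the direct sum of the corresponding spaces over the sets $O\cap U_i$. Projecting orthogonally onto it, we get a holomorphic germ $F:\mathbb C^d\times\mathcal H'\to\mathcal H$ with
$$\tau(Z)=F(t,\tau'(Z))\quad\text{for }(t,Z)\in\mathcal Z\text{ near }(t_0,Z_0).$$
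The map $(t,x)\mapsto x-\rho F(t,x)$ has Fredholm differential. By the implicit function theorem, its zero set is a finite-dimensional analytic germ at $s_0=(t_0,\tau'(Z_0))$.

We cut $S$ out of this germ by two analytic conditions. First, the power sum components of each $x_i$ must take values in the appropriate symmetric power. They then define an analytic family $Z_{i,s}$ in $V_i'$. Add the index $\infty$, with
$$V'_\infty=R\times X,\qquad V_\infty''=(D\setminus\overline{D'})\times X,\qquad Z_{\infty,s}=C_{t(s)}.$$
Second, for $i\ne j$, cover the compact set $|Z_0|\cap\overline{V_i''}\cap\overline{V_j''}$ by finitely many scales relatively compact in $V_i'\cap V_j'$, and require $Z_{i,s}=Z_{j,s}$ in each.

For $s$ near $s_0$ the supports stay near $|Z_0|$. So the cycles $Z_{i,s}|_{V_i''}$ agree on overlaps and glue to a cycle $Z_s$ in $Y$. This gives (1). The continuous map $(t,Z)\mapsto(t,\tau'(Z))$ takes values in $S$ and is a right inverse of $\varphi$, which gives (2). ∎

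## 4. The continuity principle

From now on $\Omega$ is strictly positive and $dd^c\Omega\le0$. Let $f:P\times R\dashrightarrow X$ be regular, and let $W\subset P$ be the largest open set such that $f$ extends meromorphically to $W\times D$.

Let $W^\circ$ be the set of $t\in W$ for which $\{t\}\times D$ is transverse to $p$. Transversality can fail only over $\overline{D_0}$. By the theorems of Remmert and Sard, $W\setminus W^\circ$ is therefore a nowhere dense analytic set. For $t\in W^\circ$, let $\Gamma_t\subset Y$ be the graph of $f(t,\cdot)$.

Fix $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{D_1}$, and put $v(Z)=\int_Z\chi\Omega$.

**Proposition 4.** Suppose $W\ne\emptyset$ and the extension to $W\times D$ takes values in a compact set $K$. Then $v(\Gamma_t)\to\infty$ as $t\in W^\circ$ tends to a point of $P\setminus W$. Locally, $P\setminus W=\{u=-\infty\}$ for a plurisubharmonic function $u\not\equiv-\infty$.

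*Proof.* Let $\mathcal G\subset\mathcal Z$ be the closure of $\{(t,\Gamma_t):t\in W^\circ\}$, and let $\mathcal G_t$ be its fibre over $t$. By Lemma 1 and Bishop's theorem,
$$(t,v):\mathcal G\to P\times\mathbb R\quad\text{is proper.}\tag{3}$$
We claim that $\mathcal G_{t_0}\neq\emptyset$ if and only if $t_0\in W$.

If $t_0\in W$, take a small disc through $t_0$ whose other points lie in $W^\circ$. Over the punctured disc, the $\Gamma_t$ are level divisors of a nonconstant holomorphic function on the irreducible graph of the restriction of $f$. They converge as $t\to t_0$, so $\mathcal G_{t_0}\ne\emptyset$.

For the converse we use the following observation.

**(E)** Let $O\subset P$ be a ball. If an analytic subset of $O\times Y$ is proper over $O\times D$ and equals the graph of $f$ over $O\times R_1$, then $O\subset W$.

Indeed, the irreducible component containing that graph has degree one over $O\times D$.

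Now suppose $\mathcal G_{t_0}\ne\emptyset$. By (3), $v$ attains its minimum $m$ on $\mathcal G_{t_0}$ along a compact set $\mathcal F$. Apply Lemma 3 at a point $(t_0,Z_0)\in\mathcal F$.

*Step 1: we may assume $\varphi(S)\subset\mathcal G$.* Discard the components of $S$ on which $t$ has rank less than $d$. They project to a null set, and the pairs $(t,\Gamma_t)$ with $t$ outside a null set are dense in $\mathcal G$. Hence the image of each compact neighbourhood of $s_0$ still contains a neighbourhood of $(t_0,Z_0)$ in $\mathcal G$.

Wherever $t:S\to P$ is locally biholomorphic, (E) gives $t(s)\in W$. So $t(s)\in W^\circ$ on a dense subset of $S$. There $Z_s=\Gamma_{t(s)}+E_s$, with $E_s$ a compact cycle over $\overline{D_1}$.

Suppose $E_{s_j}\neq0$ for a sequence $s_j\to s_0$. Then $v(E_{s_j})\ge c>0$, and a subsequence of $\Gamma_{t(s_j)}$ converges to an element of $\mathcal G_{t_0}$ with $v\le m-c$. This contradicts minimality. So $E_s=0$ near $s_0$, and after shrinking $S$ we have $\varphi(S)\subset\mathcal G$ by continuity.

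*Step 2: $\mathcal F$ is open in $\mathcal G_{t_0}$.* Let $\sigma:\Delta\to t^{-1}(t_0)\subset S$ be holomorphic. The cycles $Z_{\sigma(\lambda)}$ are the slices of a $(k+1)$-cycle $\mathcal I$ in $\Delta\times Y$, and
$$dd^c\,v(Z_{\sigma(\lambda)})=\operatorname{pr}_*\big(dd^c(\chi\Omega)\wedge[\mathcal I]\big).$$
Over $R_1$ we have $\mathcal I=\Delta\times C_{t_0}$, on which every $(k+1,k+1)$-form pulled back from $Y$ vanishes. Near $\overline{D_1}$ we have $dd^c(\chi\Omega)=dd^c\Omega\le0$. Thus $v(Z_s)$ is superharmonic on every disc in $t^{-1}(t_0)$.

By Step 1 it has a minimum at $s_0$. Nearby points of $t^{-1}(t_0)$ are joined to $s_0$ by chains of discs, so it equals $m$ at those points. This proves Step 2.

*Step 3: $t_0\in W$.* By Step 2 and (3), there is $\epsilon>0$ such that $v$ takes no value in $(m,m+\epsilon]$ on $\mathcal G_{t_0}$. Put $\mathcal N=\{v\le m+\epsilon\}\subset\mathcal G$.

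Choose finitely many families $S_i$ as in Step 1, with $\varphi(S_i)\subset\mathcal N$, and compact sets $S_i^*\subset S_i$ whose images cover a neighbourhood of $\mathcal F$ in $\mathcal G$. By (3), these images cover the whole part of $\mathcal N$ over a small ball $O\ni t_0$.

Let $T=\bigsqcup_i\big(S_i\cap t^{-1}(O)\big)$, with incidence set $\mathcal I_T$. The maps $T\to O$ and $\mathcal I_T\to O\times Y$ have the same images as their restrictions over $\bigsqcup S_i^*$, and those restrictions are proper. So both maps are semi-proper, and their images are analytic by Kuhlmann's theorem. The first image has interior points, hence equals $O$. The second then satisfies the hypothesis of (E). The claim is proved, and with (3) it gives the first assertion.

*Step 4.* On $W^\circ$, integration along the fibres gives $dd^cv(\Gamma_t)\le\vartheta$, where $\vartheta$ is the fibre integral of $dd^c(\chi\Omega)-\chi\,dd^c\Omega$. This integrand is supported over $R$. By regularity, $\vartheta$ is a smooth form on all of $P$.

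On a ball $P_1\Subset P$, the function $u=C|t|^2-v(\Gamma_t)$ is therefore plurisubharmonic on $W^\circ\cap P_1$ for large $C$. It is bounded above, so it extends to $W\cap P_1$ by upper limits. By the claim, it is finite there and tends to $-\infty$ at $\partial W\cap P_1$. Setting $u=-\infty$ off $W$ gives a function on $P_1$ that is plurisubharmonic or identically $-\infty$. Since $P$ is connected and $W\neq\emptyset$, the second case does not occur. ∎

## 5. Proof of Theorem A

### Extension outside a small set

Choose $r<r_0<r_1<1$, and put $D_0=\Delta^k_{r_0}$ and $D=\Delta^k_{r_1}$. Let $\Sigma\subset\Delta^d$ be the set of $t$ whose slice fails to be transverse to $p$ somewhere over $\overline R$. It is closed by properness. Stratifying the critical set shows that it lies in a countable union of complex submanifolds of dimension less than $d$. Hence $\dim_H\Sigma\le2d-2$, and $\Sigma$ disconnects no domain.

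Apply Proposition 4 to $P=P_1\setminus\Sigma$, for large polydiscs $P_1\Subset\Delta^d$. Disk-convexity supplies the compact set $K$. Pluripolar sets in $\mathbb C^d$ have Hausdorff dimension at most $2d-2$, so we obtain:
$$f\text{ extends to }(\Delta^d\setminus E)\times\Delta^k,\text{ with }E\text{ closed and }\dim_HE\le2d-2.\tag{4}$$
The domain of this extension is dense, so there is a smallest closed set $A$ outside which $f$ extends. Over each compact subset of $\Delta^{d+k}$, the values of $f$ stay in a compact subset of $X$.

To bound $\dim_HA$ we use Kaufman's projection argument (see [Ma]). For a small linear map $L:\mathbb C^k\to\mathbb C^d$, put $\pi_L(t,w)=t+Lw$. Let $A_1\subset A$ be compact. Applying (4) in the coordinates $(\pi_L,w)$ gives $\dim_H\pi_L(A_1)\le2d-2$ for all $\|L\|<\epsilon$. For $2d-2<s<2d$,
$$\int_{\|L\|<\epsilon}|t+Lw|^{-s}\,dL\le C\,|(t,w)|^{-s}.$$
Indeed, on the unit sphere either $w$ is small and $|t+Lw|\ge1/2$, or $Lw$ has uniformly bounded density in $\mathbb C^d$.

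If $\dim_HA_1>s$, Frostman's lemma gives a probability measure on $A_1$ of finite $s$-energy. Almost all its projections then have finite $s$-energy, a contradiction. Thus $\dim_HA\le2d-2$.

### Good planes and part (a)

Now $p$ refers to the extension of $f$ to $\Delta^{d+k}\setminus A$. Call an affine $(k+1)$-plane $\Pi$ *good* if it is transverse to $p$ and $\dim_H(\Pi\cap A)=0$. Write $\hat\Pi=p^{-1}(\Pi)$.

By Sard's theorem and Eilenberg's slicing inequality, almost every plane through a given $a\in A$ is good, and so is almost every translate of a given plane. Likewise, almost every $k$-plane through $a$ is transverse to $p$.

Let $\Pi$ be good, let $a\in A\cap\Pi$, and let $\Lambda\subset\Pi$ be a $k$-plane through $a$ transverse to $p$. Take affine coordinates $(t,w)$ centred at $a$ with $\Lambda=\{t=0\}$. There are arbitrarily small balls $D\subset\Lambda$ about $a$ with $\partial D\cap A=\emptyset$. For a thin ring $R$ and a small ball $P$, the map $f|_{P\times R}$ is regular, and
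$$P\setminus W=t\big(A\cap(P\times D)\big).$$
This closed set meets the line $\ell=t(\Pi)$ in a set of dimension zero. So it contains neither $\ell\cap P$ nor the nearby parallel discs. Proposition 4 gives:

**(∗)** The set $t(A\cap(P\times D))$ is pluripolar, and it meets $\ell$ and all nearby parallel lines in polar sets.

Given $a\in A$, choose a good plane through $a$ and coordinates on it whose $k+1$ coordinate hyperplanes are transverse to $p$. Applying (∗) to each hyperplane proves (a) and the local pluripolarity of $A$.

We also obtain that $\lambda(A\cap\Pi)$ is polar, for every good $\Pi$ and every nonconstant affine function $\lambda:\Pi\to\mathbb C$. Indeed, $\lambda\circ p$ has countably many critical values on $\hat\Pi$, and (∗) applies at each point of $A\cap\Pi$ over a noncritical value.

### A potential estimate

Let $\Pi$ be good, and let $A'$ be a compact, relatively open subset of $A\cap\Pi$. A *cutoff for $A'$* is a function $\chi\in C_c^\infty(\Pi\cap\Delta^{d+k})$ with $0\le\chi\le1$, equal to $1$ near $A'$, whose support misses $A\setminus A'$.

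**Lemma 5.** Let $\Psi$ be a smooth positive $(k,k)$-form on $\hat\Pi$, defined over a neighbourhood of $\operatorname{supp}\chi$, with $dd^c\Psi\le0$. Put
$$\Theta=dd^c(\chi\Psi)-\chi\,dd^c\Psi,\qquad v_\lambda(c)=\int_{\{\lambda=c\}}\chi\Psi .$$
Then $v_\lambda\in L^1(\mathbb C)$, and $\nu=\lambda_*\Theta-dd^cv_\lambda$ is a positive measure with compact support and mass $\int\Theta$. Outside $\lambda(A')$ it equals $-\lambda_*(\chi\,dd^c\Psi)$. If $\nu=0$, then $v_\lambda$ is essentially bounded.

*Proof.* The form $\Theta$ is smooth and compactly supported on $\hat\Pi$. For $c$ in a compact set, the plurisubharmonic functions $\log|\lambda-c|$ are bounded in $L^1_{loc}(\hat\Pi)$. So the potential $Q(c)=\int\log|\lambda-c|\,\Theta$ of $\lambda_*\Theta$ is locally bounded.

Outside $\lambda(A')$, the map $\lambda\circ p$ is proper on the support of $\chi$. There
$$dd^c(Q-v_\lambda)=-\lambda_*(\chi\,dd^c\Psi)\ge0.$$
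Since $v_\lambda\ge0$, the function $Q-v_\lambda$ is locally bounded above on $\mathbb C$. It therefore extends subharmonically across the compact polar set $\lambda(A')$. All the assertions follow, because $v_\lambda$ has compact support. ∎

### Part (b)

Assume $dd^c\Omega=0$, and put
$$\mu(B)=-\langle[d^c\Omega],f_*[\partial B]\rangle.$$
This number does not change under small motions of $B$. We may therefore assume that $B$ lies in a good plane $\Pi$, and that some $a\in A'=A\cap B$ lies on a hyperplane $\{\lambda=0\}\subset\Pi$ transverse to $p$. We may also take $\partial B$ transverse to $p$.

Apply Lemma 5 with $\Psi=q^*\Omega$. The integral of $\Theta=dd^c(\chi\Omega)$ does not depend on the cutoff. Taking $\chi=1$ near $\overline B$ and using Stokes' theorem, we get
$$\mu(B)=\int_{\hat\Pi}dd^c(\chi\Omega)=\nu(\mathbb C)\ge0.\tag{5}$$

Suppose $\mu(B)=0$. Then $v_\lambda$ is bounded. In the regular setting constructed at $a$ for (∗), almost every small $t\in\ell$ lies in $W^\circ$ and satisfies $v(\Gamma_t)\le\|v_\lambda\|_\infty$. Proposition 4 gives $0\in W$, contradicting $a\in A$. Hence $\mu(B)>0$.

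### Part (c)

Suppose $A\ne\emptyset$. By (b), the period group is $\delta\mathbb Z$ with $\delta>0$. In a neighbourhood as in (a), $\mu(\{z'\}\times B)=N\delta$ is independent of $z'$.

Each slice $A_{z'}$ is totally disconnected. If it has at least $j$ points, it splits into $j$ nonempty compact open pieces, each contributing at least $\delta$ by (b). So $A_{z'}$ has at most $N$ points. Give each point $b$ the weight $\mu_b\in\delta\mathbb N$ of a small ball around it. Since $\mu$ is invariant under small motions, the cycles $\sum_b(\mu_b/\delta)[b]$ define a continuous map $P'\to\operatorname{Sym}^NB$. It suffices to show that this map is holomorphic.

Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, equal to $1$ near all the slices. Let $\lambda$ be a nonzero linear form on $\mathbb C^{k+1}$. The form $\lambda^jdd^c(\chi\Omega)$ is $\bar\partial$-closed, and its support is proper over $P'$. Its direct image is thus a holomorphic function of $z'$.

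For almost every $z'$ the plane over $z'$ is good, and this function equals the fibre integral. Since $dd^c\lambda^j=0$, we may replace $\chi$ in the fibre integral by a sum of cutoffs for the individual points $b$. For each $b$, the measure $\nu$ of Lemma 5 is the mass $\mu_b$ at $\lambda(b)$. Hence the fibre integral is $\sum_b\mu_b\lambda(b)^j$.

By continuity, all these power sums are holomorphic in $z'$. So $A\cap(P'\times B)$ is an analytic branched covering of $P'$. Theorem A is proved. ∎

## 6. Proof of Theorem B

Take $k=n-1$ and $\Omega=\omega^{n-1}$, where $\omega$ is a Gauduchon metric, so that $dd^c\Omega=0$.

### Part (c)

Suppose $A\ne\emptyset$ in Theorem A. Choose a good plane $\Pi\cong\mathbb C^n$ and a ball $B\subset\Pi$ with $A'=A\cap B\ne\emptyset$ and $\partial B\cap A=\emptyset$. Let $\chi\in C^\infty_c(B)$ be a cutoff for $A'$.

Since $\dim_HA'=0$, the set $B\setminus A'$ is simply connected, and so is its modification $\hat B$. Thus $q$ lifts to a map $\tilde q:\hat B\to\tilde X$ into the universal cover.

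*Step 1: the lower-order masses are finite.* By Lemma 5 with $\Psi=q^*\Omega$, the function $v_\lambda$ is integrable for each coordinate $\lambda=z_i$. Apply Lemma 1 on almost every hyperplane $\{z_i=c\}$, integrate in $c$, and sum over $i$. This gives
$$\int_{\hat B}\chi\,\beta\wedge(\beta+\omega)^{n-1}<\infty.\tag{6}$$

*Step 2: a weighted top mass is finite.* We twist the Gauduchon form by a real character, a device used for surfaces in [AD]. By Theorem A(b), $[d^c\Omega]\ne0$. By Poincaré duality there is a closed real $1$-form $\theta$ with period group $\mathbb Z$ and $\int_X\theta\wedge d^c\Omega<0$. Write $\theta=d\phi$ on $\tilde X$.

The operator $Lh=dd^c(h\Omega)/\omega^n$ is elliptic of index zero on $X$, and $L1=0$. By the maximum principle its kernel consists of the constants. Its image therefore consists of the functions of mean zero. The identity
$$dd^c(\phi\Omega)=d(d^c\phi\wedge\Omega)+\theta\wedge d^c\Omega$$
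shows that $L\phi$ descends to $X$ and has negative mean. After adding to $\phi$ a function on $X$, we may assume that $L\phi$ is a negative constant. For small $\epsilon>0$ we then have
$$Le^{\epsilon\phi}=e^{\epsilon\phi}\big(\epsilon L\phi+O(\epsilon^2)\big)\le-c\,e^{\epsilon\phi},\qquad c>0.$$
Lemma 5 with $\Psi=\tilde q^*(e^{\epsilon\phi}\Omega)$ yields
$$\int_{\hat B}\chi\,\tilde q^*(e^{\epsilon\phi}\omega^n)<\infty.\tag{7}$$

*Step 3: the map covers an end of $\tilde X$.* By (6) and (7), the graph $\tilde\Gamma=(p,\tilde q)(\hat B)$ has locally finite volume in $B\times\tilde X$. Compact polar sets in $\mathbb C$ are complete polar. So $A'\times\tilde X$ lies in the closed complete pluripolar set $\lambda^{-1}(\lambda(A'))\times\tilde X$, on which $\tilde\Gamma$ has no mass. By El Mir's theorem, $[\tilde\Gamma]$ is closed in $B\times\tilde X$.

The direct image of $\chi[\tilde\Gamma]$ in $\tilde X$ is the locally integrable function
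$$N(x)=\sum_{\tilde q(y)=x}\chi(y).$$
By closedness, it is locally constant outside the compact set $K_0=\tilde q(p^{-1}(\operatorname{supp}d\chi))$.

Suppose $N$ vanishes on every unbounded component of $\tilde X\setminus K_0$. Then $N$ has compact support, so $\int\chi\,q^*\omega^n<\infty$. By (6) and El Mir's theorem, the graph $\Gamma$ of $f$ defines a closed current in $B\times X$. Now (5) gives $\mu(B)=\int_\Gamma dd^c(\chi\Omega)=0$, contradicting Theorem A(b).

Hence $N$ is a positive constant on some unbounded component $E$. By (7), $\int_Ee^{\epsilon\phi}\omega^n<\infty$. The function $\phi$ is Lipschitz, and a ball centred in $E$ that misses $K_0$ lies in $E$. It follows that
$$\overline E\cap\{\phi\ge c\}\ \text{ is compact for every }c\in\mathbb R.\tag{8}$$
Otherwise $E$ would contain infinitely many disjoint unit balls with weighted volume bounded below.

*Step 4: the fundamental group.* Let $G_0\subset\pi_1(X)$ be the group of deck transformations preserving $\phi$. It is normal, with quotient $\mathbb Z$. We show that it is finite.

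Fix $c<\min_{K_0}\phi$. Since $X$ is compact, there is $C_0$ such that every $x\in\tilde X$ is moved a distance at most $C_0$ by some deck transformation $\gamma$ with $\phi\circ\gamma=\phi-1$. (Take a suitable conjugate of one fixed such element.) By (8) we can choose $x\in E$ with $\phi(x)$ so negative that all the points $\gamma^jx$, $j\ge0$, lie in one component $E'$ of $\{\phi<c\}$. Then $E'\subset E$, and by (8) the stabilizer $G'$ of $E'$ in $G_0$ is finite.

Let $g\in G_0$. The distance from $\gamma^jgx$ to $\gamma^jx$ is independent of $j$, while $\phi(\gamma^jx)\to-\infty$. So $\gamma^jgx\in E'$ for large $j$, which means that $\gamma^jg\gamma^{-j}\in G'$. Thus every finite subset of $G_0$ has at most $|G'|$ elements, and $G_0$ is finite.

*Step 5: tensors.* Let $\sigma\in H^0(X,(T^*X)^{\otimes m})$. By the theorems of Riemann and Hartogs, $f^*\sigma$ extends holomorphically to $B$. Its coefficients are thus bounded on $\operatorname{supp}\chi$. Expanding it in the $dz_i$ at points where $f$ is locally biholomorphic, we get
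$$q^*\big(|\sigma|^{2/m}\omega^n\big)\le C\,\beta\wedge\omega^{n-1}$$
over $\operatorname{supp}\chi$. By (6), $\int_E|\sigma|^{2/m}\omega^n<\infty$. But $E$ contains infinitely many disjoint balls that each project onto $X$. Hence $\sigma=0$.

This proves (c) for maps from Hartogs figures. It will also cover (b), since an isolated singular point can be surrounded by a Hartogs figure.

### Part (a)

If $A\ne\emptyset$, then $b_{2n-1}(X)=b_1(X)=1$ by what we have just proved. The periods of $d^c\Omega$ therefore form a cyclic group, and Theorem A(c) applies.

### Part (b)

Here "extends" means "extends meromorphically outside a closed discrete set". Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $M$. By the maximum principle, no component of $\{\rho>c\}$ is relatively compact. So an extension of $f$ from a neighbourhood of infinity to $\{\rho>c\}$ is unique.

Suppose $f$ extends to $\{\rho>c\}$. To pass below the level $c$, it suffices to find near each point $x$ of that level an extension agreeing with $f$ on the side $\{\rho>c\}$. Indeed, choose these extensions on small geodesic balls centred on the level set, and shrink the radii by a factor of three. If two shrunken balls meet, the smaller lies in the original ball of the larger. It also meets $\{\rho>c\}$, so the two extensions agree on it.

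*Regular points.* At a regular point $x$ there are coordinates $(t,w)\in\mathbb C\times\mathbb C^{n-1}$ with
$$\rho-c\ge\operatorname{Re}t+\epsilon(|t|^2+|w|^2).$$
Then $f$ is meromorphic on a small Hartogs figure $(P\times R)\cup(U\times D)$, where $U$ is $P\cap\{\operatorname{Re}t>0\}$ minus a relatively closed countable set. Part (a) with $d=1$ extends $f$ to $P\times D$. The extension agrees with $f$ on $U\times D$, hence on the side $\{\rho>c\}$ near $x$. So $f$ extends across any interval of regular values, for any such $\rho$.

*Critical points.* Take $\rho$ Morse, with one critical point on each critical level. Near a critical point $x$ of level $c$, choose real coordinates with $\rho=c+y_1^2+y_2^2\pm\cdots$. There are at least $n\ge2$ positive squares, so $\{\rho>c\}$ is connected in small coordinate balls about $x$.

Put $\rho'=\rho+2\epsilon\eta y_1$, where $\eta$ is a cutoff equal to $1$ near $x$. Fix a small $\delta>0$, and then take $\epsilon>0$ much smaller. The function $\rho'$ is strictly plurisubharmonic and has no critical value in $(c-\epsilon^2,c+\delta]$. Also $\{\rho'>c+\delta\}\subset\{\rho>c\}$.

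By the regular case, $f$ extends from $\{\rho'>c+\delta\}$ to $\{\rho'>c-\epsilon^2\}$, which contains $x$. The positive $y_1$-axis joins $x$ to $\{\rho'>c+\delta\}$ inside both this set and $\{\rho>c\}$. So the new extension agrees with $f$ along the axis, and hence on $\{\rho>c\}$ near $x$.

Thus $f$ extends to $M$. The extension agrees with the given map on the connected set $M\setminus K$. Its singular set is therefore a closed discrete subset of $K$, and is finite. ∎

## 7. Weak normality

Following [IN], meromorphic maps $f_j$ converge *weakly* to a meromorphic map $f$ if they converge locally uniformly, as holomorphic maps, outside an analytic set of codimension at least two.

**Corollary C.** Let $X$ be compact and connected, and assume one of the following.

1. $X$ carries a strictly positive $(k,k)$-form $\Omega$ with $d^c\Omega$ exact. This includes $k$-Kähler manifolds, and balanced manifolds when $k=\dim X-1$.
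2. $k=\dim X-1$, and $X$ fails one of the conclusions of Theorem B(c).

Then every meromorphic map $H^k_d\dashrightarrow X$ extends to $\Delta^{d+k}$. A sequence of meromorphic maps $\Delta^{d+k}\dashrightarrow X$ that converges weakly on $H^k_d$ converges weakly on $\Delta^{d+k}$. Thus a set of weak normality that contains a $k$-concave Hartogs figure contains the corresponding polydisc.

*Proof.* Extension follows from Theorems A(b) and B(c). By [IN, Theorem 3(a)], weak convergence of maps into a disk-convex manifold propagates to the envelope of holomorphy whenever the maps and their limit extend there. The envelope of $H^k_d$ is $\Delta^{d+k}$. ∎

For $k=1$, Ivashkovich and Neji prove the convergence statement assuming only $dd^c\Omega=0$. For $k=2$ that assumption is not enough.

**Example.** Let $\pi:\hat{\mathbb B}\to\mathbb B$ be the blow-up of the unit ball of $\mathbb C^3$ at $0$. In the chart where $\pi(x)=(x_1,x_1x_2,x_1x_3)$, put $\sigma(z)=z/2$. Gluing the two boundary spheres of $\hat{\mathbb B}\setminus\sigma(\mathbb B)$ by $\sigma\circ\pi$ gives a compact threefold $X$, by Kato's construction [Ka].

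The quotient map continues to holomorphic maps
$$\psi:\mathbb B\setminus0\to X,\qquad\hat\psi:\hat{\mathbb B}\setminus\{\sigma(0)\}\to X,$$
with $\hat\psi=\psi\circ\pi$ off the exceptional divisor and $\hat\psi\circ\sigma=\psi$. The map $\psi$ is not meromorphic at $0$, because the glued sphere does not separate $X$ and so is not homologous to zero.

On the ball of radius $1/2$, the maps
$$f_j(z)=\psi(z_1,\,z_2,\,z_1z_3+1/j),\qquad j\ge4,$$
are holomorphic. Off the line $\{z_1=z_2=0\}$ they converge to $f=\psi\circ g$, where $g(z)=(z_1,z_2,z_1z_3)$.

The meromorphic map $\pi^{-1}\circ g$ sends $(0,0,z_3)$ to the line $\{[a:b:az_3]\}$ in the exceptional divisor. This line contains $\sigma(0)=[1:0:0]$ only when $z_3=0$. So $f=\hat\psi\circ\pi^{-1}\circ g$ is meromorphic off the origin. It is not meromorphic at the origin, since $f(x_1,x_1x_2,x_3)=\psi(2x)$. The set of weak normality of $(f_j)$ is therefore exactly the punctured ball.
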